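\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[english]{babel}

\newtheorem{de}{Definition}[section]
\newtheorem{theo}[de]{Theorem}
\newtheorem{prop}[de]{Proposition}
\newtheorem{lemma}[de]{Lemma}
\newtheorem{cor}[de]{Corollary}

\newcommand{\Out}{\mathrm{Out}(F_N)}
\newcommand{\Aut}{\mathrm{Aut}(F_N)}
\newcommand{\Supp}{\mathrm{Supp}}
\newcommand{\Cyl}{\mathrm{Cyl}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\dsym}{d^{sym}}

\title{Horofunctions on outer space, and convex cocompact subgroups of $\mathrm{Out}(F_N)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a finitely generated subgroup of $\Out$ is convex cocompact if and only if its orbits in outer space are quasi-isometrically embedded and all its elements of infinite order are fully irreducible. We deduce a converse to a theorem of Dowdall and Taylor: a subgroup that defines a hyperbolic extension of $F_N$ is convex cocompact as soon as its elements of infinite order are fully irreducible. The proof studies invariant measures on pairs of horofunctions of outer space. Its main step says that the growth rate of an equivariant family of geodesic currents under a cocycle of automorphisms is determined by its support.
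\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Convex cocompact subgroups of mapping class groups were introduced by Farb and Mosher \cite{FM02}. They are the finitely generated subgroups whose orbits in the curve graph are quasi-isometrically embedded \cite{KL08,Ham05}. Two theorems allow one to recognize them without looking at the curve graph. First, for a closed surface, a subgroup is convex cocompact if and only if the associated extension of the surface group is hyperbolic \cite{FM02,Ham05}. Second, Bestvina, Bromberg, Kent and Leininger proved that a finitely generated subgroup is convex cocompact if and only if it is undistorted and its elements of infinite order are pseudo-Anosov \cite{BBKL20}. Our goal is to obtain criteria of both kinds for the group $\Out$ of outer automorphisms of a free group of rank $N\ge 3$.

A finitely generated subgroup $\Gamma\subseteq\Out$ is \emph{convex cocompact} if its orbit maps to the free factor complex $FF_N$ are quasi-isometric embeddings \cite{HH18}. An outer automorphism is \emph{fully irreducible} (resp.\ \emph{atoroidal}) if none of its positive powers fixes the conjugacy class of a nontrivial proper free factor (resp.\ of a nontrivial element). We say that $\Gamma$ is \emph{purely fully irreducible} (resp.\ \emph{purely atoroidal}) if all its elements of infinite order have this property. The preimage $E_\Gamma$ of $\Gamma$ in $\Aut$ is an extension of $F_N$ by $\Gamma$.

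Dowdall and Taylor proved that $E_\Gamma$ is hyperbolic if $\Gamma$ is convex cocompact and purely atoroidal \cite{DT18}. The literal converse is false, since every atoroidal automorphism has a hyperbolic mapping torus \cite{Bri00}, even when it preserves a free factor. Their work thus leaves the question of whether reducible elements are the only obstruction. They obtained a converse in \cite{DT17} under a uniform geometric hypothesis: the elements of proper free factors should have uniformly bounded width in $E_\Gamma$. The characterizations of convex cocompactness through the action on outer space $CV_N$ also rest on a uniform hypothesis, namely a Morse or contraction property of the orbits \cite{HH18,DT19}. We replace these hypotheses by a condition on individual elements. In the following statement, outer space carries the symmetrized Lipschitz metric.

\begin{theo}\label{intro-main}
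Let $N\ge 3$, and let $\Gamma\subseteq\Out$ be a finitely generated subgroup. The following assertions are equivalent.
\begin{itemize}
\item The group $\Gamma$ is convex cocompact.
\item The group $\Gamma$ is purely fully irreducible, and its orbit maps to $CV_N$ are quasi-isometric embeddings.
\end{itemize}
\end{theo}

We do not assume that $\Gamma$ is hyperbolic, nor that it is purely atoroidal. Theorem \ref{intro-main} answers the above question on extensions.

\begin{theo}\label{intro-extension}
Let $N\ge 3$, and let $\Gamma\subseteq\Out$ be a subgroup. The following assertions are equivalent.
\begin{itemize}
\item The group $\Gamma$ is convex cocompact and purely atoroidal.
\item The group $\Gamma$ is purely fully irreducible, and $E_\Gamma$ is hyperbolic.
\end{itemize}
\end{theo}

It also shows that for a hyperbolic subgroup, convex cocompactness can be read off from the stretch factors of its elements (Corollary \ref{stretch}).

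The hypothesis on orbits in Theorem \ref{intro-main} is a priori stronger than asking that $\Gamma$ be undistorted for the word metric of $\Out$, which would be the literal analogue of \cite{BBKL20}. We do not know whether this weaker hypothesis suffices. The proof in \cite{BBKL20} relies on Masur and Minsky's distance formula, and we use no analogue of it.

\bigskip

Our argument is ergodic, and follows the strategy that Horbez used in \cite{Hor16} to study growth under random automorphisms. Horofunctions for the Lipschitz metric are expressed by logarithms of lengths. As in the work of Karlsson and Ledrappier \cite{KL06}, linear escape in $CV_N$ is then recorded by an invariant measure on a bundle of horofunctions. Finally, any canonical object that takes countably many values, such as a finite family of free factors, has to be preserved by part of the group.

There is no random walk in our problem, so we build a stationary process from a sequence of geodesic words in $\Gamma$ that make sublinear progress in $FF_N$. Drift is not continuous under such limits, and one horofunction does not retain enough information. We therefore keep track of two of them, one from each end of the word. In the limit we get two equivariant families of geodesic currents with different growth rates. Full irreducibility forces both to be dual to arational trees, and the lack of progress in $FF_N$ forces these trees to be equivalent. This contradicts the following theorem, which involves no irreducibility assumption (see Section \ref{sec-cocycles} for the definitions).

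\begin{theo}\label{intro-support}
Let $\mu$ and $\nu$ be two equivariant families of projective currents over a cocycle that takes finitely many values in $\Out$. If $\mu$ and $\nu$ almost surely have the same support, then they almost surely have the same Lyapunov exponent.
\end{theo}

Theorem \ref{intro-support} plays the role of a unique ergodicity criterion, such as the one of Namazi, Pettet and Reynolds for recurrent folding lines \cite{NPR14}. It does not require the cocycle to follow a folding line. Its proof adapts the fact, used by Bestvina, Feighn and Handel \cite{BFH97}, that long enough legal segments survive the iteration of a train track map. A lemma of Karlsson and Margulis \cite{KM99} replaces the train track structure.

\bigskip

Section \ref{sec-background} collects the results we need about outer space, currents and arational trees. In Section \ref{sec-arational}, we relate currents dual to arational trees to distances in $FF_N$. Theorem \ref{intro-support} is proved in Section \ref{sec-growth}. In Section \ref{sec-cc}, we prove Theorem \ref{intro-main} and derive its consequences.

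\section{Background on outer space}\label{sec-background}

\subsection{Outer space and the Lipschitz metric}

Throughout the paper, we assume that $N\ge 3$. Let $cv_N$ be the space of free, minimal, isometric $F_N$-actions on simplicial metric trees. Let $\overline{cv_N}$ be the space of nontrivial minimal very small $F_N$-trees, with the topology given by the translation lengths $||g||_T$. Their projectivizations are outer space $CV_N$ and its compactification $\overline{CV_N}$, see \cite{CV86,CM87}. We let $\Out$ act on the left, by $||g||_{\Phi T}=||\Phi^{-1}(g)||_T$.

We fix a free basis $X$ of $F_N$, and denote by $b$ its Cayley tree. An element of $F_N$ is \emph{primitive} if it belongs to a free basis. We will only use the Lipschitz metric $d$ on the orbit of $b$, where it is given by the following formula. We set $\dsym(x,y):=d(x,y)+d(y,x)$.

\begin{theo}[White, see {\cite[Proposition 3.15]{FM11}}]\label{White}
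For all $\Phi,\Psi\in\Out$, we have
$$d(\Phi b,\Psi b)=\log\sup_{g\neq e}\frac{||g||_{\Psi b}}{||g||_{\Phi b}},$$
and the supremum is achieved by a primitive element $g$ with $||g||_{\Phi b}\le 2$.
\end{theo}

For $T\in\overline{cv_N}$, let $||T||$ be the maximum of $||g||_T/||g||_b$ over the finitely many primitive conjugacy classes with $||g||_b\le 2$. This function is continuous and homogeneous, and it is positive by Serre's lemma. Hence $\{T\in\overline{cv_N}:||T||=1\}$ is compact. We have $||\Phi b||=e^{d(b,\Phi b)}$, and this tends to $+\infty$ as $\Phi$ leaves the finite subsets of $\Out$.

\subsection{Geodesic currents and horofunctions}

A \emph{line} is an ordered pair $\ell=(\ell^-,\ell^+)$ of distinct points of $\partial F_N$. We denote by $\partial^2F_N$ the space of lines. A \emph{lamination} is a nonempty closed subset of $\partial^2F_N$ that is invariant under $F_N$ and under the flip. It is \emph{minimal} if it contains no smaller lamination. A \emph{current} is a Radon measure on $\partial^2F_N$ with the same invariance, so the support of a nonzero current is a lamination. Every $g\neq e$ defines a rational current $\eta_g$, carried by the translates of its axis. The non-zero atoms of a current are located on such axes, because the orbit of any other line meets some compact set infinitely often. The space $\mathbb{P}Curr_N$ of projective classes $[\mu]$ of nonzero currents is compact and metrizable. We denote by $\mathbb{P}M_N$ the closure of $\{[\eta_g]: g\text{ primitive}\}$.

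\begin{theo}[Kapovich--Lustig \cite{KL09,KL10}]\label{intersection}
There is a continuous $\Out$-invariant pairing $\langle\cdot,\cdot\rangle:\overline{cv_N}\times Curr_N\to\mathbb{R}_+$, homogeneous in the first variable and linear in the second, such that $\langle T,\eta_g\rangle=||g||_T$. If $\langle T,\mu\rangle=0$, then $\Supp(\mu)$ is contained in the dual lamination $L(T)$ of $T$.
\end{theo}

We say that $T$ and $\mu$ are \emph{dual} if $\langle T,\mu\rangle=0$. A tree in $cv_N$ is dual to no nonzero current. We write $|\mu|:=\langle b,\mu\rangle$, so that $\langle\Phi b,\mu\rangle=|\Phi^{-1}\mu|$. If $B$ is the Cayley tree of any free basis, then
\begin{equation}\label{eq-length}
\langle B,\mu\rangle=\tfrac12\,\mu(\{\text{lines that pass through the vertex $e$ of $B$}\}).
\end{equation}

For $[\mu]\in\mathbb{P}M_N$, the function $x\mapsto\log(\langle x,\mu\rangle/|\mu|)$ is, up to the normalization of volumes, a horofunction of outer space for the backward Lipschitz metric \cite[Section 4]{Hor16}. These are the horofunctions we will work with, and we will only need this formula.

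\subsection{The free factor complex and arational trees}

The vertices of $FF_N$ are the conjugacy classes of nontrivial proper free factors, and its edges correspond to inclusions. We denote by $d_{FF}$ its graph metric, and by $\langle g\rangle$ the vertex defined by a primitive element $g$. For $T\in cv_N$, let $\pi(T)$ be any free factor carried by a proper subgraph of $T/F_N$. The map $\pi$ is coarsely well-defined and coarsely Lipschitz for $d$, and $FF_N$ is Gromov hyperbolic \cite{BF14}. We set $\ast:=\pi(b)$.

A tree $T\in\overline{cv_N}\smallsetminus cv_N$ is \emph{arational} if every proper free factor acts freely and discretely on its minimal subtree in $T$. Two arational trees are \emph{equivalent} if they have the same dual lamination.

\begin{theo}[Bestvina--Reynolds {\cite[Section 8]{BR15}}, Hamenst\"adt \cite{Ham12}]\label{boundary}
Every arational tree $T$ determines a point $\partial\pi(T)$ in the Gromov boundary $\partial FF_N$, and $\partial\pi(T)=\partial\pi(T')$ if and only if $T$ and $T'$ are equivalent. If a sequence of trees $T_i\in cv_N$ converges to an arational tree $T$, then $\pi(T_i)$ converges to $\partial\pi(T)$.
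\end{theo}

\begin{theo}[Reynolds \cite{Rey12}, Coulbois--Hilion--Reynolds \cite{CHR15}, Bestvina--Reynolds {\cite[Proposition 4.2 and Theorem 4.4]{BR15}}]\label{duality}
Let $T$ be an arational tree.
\begin{enumerate}
\item Either $T$ is free, or $T$ is dual to a measured lamination on a surface with one boundary component. In the latter case, the elliptic elements are the conjugates of the powers of the boundary curve.
\item The lamination $L(T)$ is the union of a minimal lamination $\Lambda(T)$ without isolated lines and of countably many other lines.
\item If $[\mu]\in\mathbb{P}M_N$ is dual to $T$, then every tree dual to $\mu$ is arational and equivalent to $T$.
\end{enumerate}
\end{theo}

Notice that $\Lambda(T)$ is the set of condensation points of $L(T)$, so it only depends on the equivalence class of $T$.

\begin{theo}[Reynolds \cite{Rey12}, see \cite{Hor16b} for measurability]\label{reducing}
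There is a measurable $\Out$-equivariant map that assigns to every non-arational tree in $\overline{CV_N}\smallsetminus CV_N$ a nonempty finite set of vertices of $FF_N$.
\end{theo}

\section{Arational currents}\label{sec-arational}

We say that $[\mu]\in\mathbb{P}M_N$ is \emph{arational} if $\mu$ is dual to an arational tree $T$. By Theorems \ref{boundary} and \ref{duality}, the point $\xi(\mu):=\partial\pi(T)$ and the lamination $\Lambda(\mu):=\Lambda(T)$ do not depend on the choice of $T$. Moreover, if $\xi(\mu)=\xi(\nu)$, then $\Lambda(\mu)=\Lambda(\nu)$.

\subsection{Supports and limit points}

Given a current $\mu$, we denote by $\mu^0$ its non-atomic part. This is again a current, and the map $\mu\mapsto\mu^0$ is Borel and equivariant.

\begin{lemma}\label{nonatomic}
If $[\mu]$ is arational, then $\mu^0\neq 0$ and $\Supp(\mu^0)=\Lambda(\mu)$.
\end{lemma}

\begin{proof}
Let $T$ be an arational tree dual to $\mu$. If $\mu$ has an atom on the axis of $g$, then $\mu\ge t\eta_g$ for some $t>0$, so $g$ is elliptic in $T$. Therefore, if $\mu^0=0$, the tree $T$ comes from a surface, and $\mu$ is a multiple of the current of the boundary curve. Then $\mu$ is dual to the trees of all measured laminations of this surface. They are not all equivalent to $T$, which contradicts Theorem \ref{duality}(3). So $\mu^0\neq 0$.

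The current $\mu^0$ is supported on $L(T)$, and gives measure zero to the countable set $L(T)\smallsetminus\Lambda(T)$. Its support is thus a sublamination of $\Lambda(T)$, and we conclude by minimality.
\end{proof}

\begin{lemma}\label{convergence}
Let $[\mu]$ be arational, and let $(g_i)$ be a sequence of primitive elements such that $[\eta_{g_i}]$ converges to $[\mu]$. Then $\langle g_i\rangle$ converges to $\xi(\mu)$.
\end{lemma}

\begin{proof}
Let $T_i\in cv_N$ be the universal cover of a rose in which one petal represents $g_i$. By making this petal short and rescaling, we can assume that $||T_i||=1$ and $||g_i||_{T_i}\le 1/i$. Then $\langle T_i,\eta_{g_i}/|\eta_{g_i}|\rangle$ tends to $0$, so every limit point $T$ of $(T_i)$ is dual to $\mu$. Hence $T$ is arational and $\partial\pi(T)=\xi(\mu)$. As we may take $\pi(T_i)=\langle g_i\rangle$, the lemma follows from Theorem \ref{boundary}.
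\end{proof}

\subsection{Counting translates along a geodesic}

The next lemma is a form of weak proper discontinuity for the action on $FF_N$, expressed in terms of currents.

\begin{lemma}\label{wpd}
Let $[\mu]$ be arational, and let $R\ge 0$. There is a neighborhood $V$ of $[\mu]$ in $\mathbb{P}M_N$ such that only finitely many $\Phi\in\Out$ satisfy both $d_{FF}(\ast,\Phi\ast)\le R$ and $\Phi V\cap V\neq\emptyset$.
\end{lemma}

\begin{proof}
Otherwise, we can find pairwise distinct elements $\Phi_i$ with $d_{FF}(\ast,\Phi_i\ast)\le R$, and currents $\mu_i$ such that both $[\mu_i]$ and $[\Phi_i\mu_i]$ converge to $[\mu]$. We normalize $\mu$ by $|\mu|=1$. After passing to a subsequence, the trees $\Phi_ib/||\Phi_ib||$ and $\Phi_i^{-1}b/||\Phi_i^{-1}b||$ converge to trees $T$ and $T'$. Their projections to $FF_N$ stay bounded, so $T$ and $T'$ are not arational by Theorem \ref{boundary}. By Theorem \ref{duality}(3), we get $\langle T,\mu\rangle>0$ and $\langle T',\mu\rangle>0$. Now
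$$\frac{|\Phi_i\mu_i|}{|\mu_i|}=\frac{\langle\Phi_i^{-1}b,\mu_i\rangle}{|\mu_i|}=||\Phi_i^{-1}b||\,\big(\langle T',\mu\rangle+o(1)\big)$$
and
$$\frac{|\mu_i|}{|\Phi_i\mu_i|}=\frac{\langle\Phi_ib,\Phi_i\mu_i\rangle}{|\Phi_i\mu_i|}=||\Phi_ib||\,\big(\langle T,\mu\rangle+o(1)\big).$$
Both quantities tend to $+\infty$, while their product is $1$. This is a contradiction.
\end{proof}

\begin{prop}\label{count}
Let $[\mu]$ and $[\nu]$ be arational, with $\xi(\mu)\neq\xi(\nu)$. There exist an open neighborhood $U$ of $([\mu],[\nu])$ in $\mathbb{P}M_N\times\mathbb{P}M_N$ and $C>0$ such that for all primitive elements $g$ and $h$, we have
$$\#\left\{\Phi\in\Out:(\Phi^{-1}[\eta_g],\Phi^{-1}[\eta_h])\in U\right\}\le C\big(d_{FF}(\langle g\rangle,\langle h\rangle)+1\big).$$
\end{prop}

\begin{proof}
By Lemma \ref{convergence}, and since $\xi(\mu)\neq\xi(\nu)$, the Gromov product of $\langle g\rangle$ and $\langle h\rangle$ at $\ast$ is bounded for $([\eta_g],[\eta_h])$ in some open neighborhood $U_0$ of $([\mu],[\nu])$. By hyperbolicity, there is $R\ge 0$ such that for all these pairs, every geodesic from $\langle g\rangle$ to $\langle h\rangle$ has a vertex at distance at most $R$ from $\ast$. We apply Lemma \ref{wpd} to $[\mu]$ and $2R$. This gives an open set $V$ and a finite subset $E\subseteq\Out$. Let $U:=U_0\cap(V\times\mathbb{P}M_N)$.

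Let now $g$ and $h$ be arbitrary primitive elements, and let $\sigma$ be a geodesic from $\langle g\rangle$ to $\langle h\rangle$. If $\Phi$ belongs to the set we are counting, then $\Phi\ast$ is at distance at most $R$ from some vertex $v(\Phi)$ of $\sigma$. If $v(\Phi)=v(\Psi)$, then $\Phi^{-1}\Psi$ moves $\ast$ by at most $2R$, and sends $\Psi^{-1}[\eta_g]\in V$ to $\Phi^{-1}[\eta_g]\in V$. So $\Phi^{-1}\Psi\in E$. The map $v$ is therefore at most $\#E$-to-one.
\end{proof}

\section{Growth of currents under cocycles of automorphisms}\label{sec-growth}

\subsection{Background on cocycles}\label{sec-cocycles}

Let $\tau$ be an invertible measure-preserving transformation of a standard probability space $(Y,m)$, not necessarily ergodic. Let $s:Y\to\Out$ be a measurable map with finite image. The associated \emph{cocycle} is
$$\gamma_n(y):=s(y)s(\tau y)\cdots s(\tau^{n-1}y).$$
A measurable map $\theta$ from $Y$ to an $\Out$-space is \emph{equivariant} if $\theta(\tau y)=s(y)^{-1}\theta(y)$ almost surely. It then satisfies $\theta(\tau^ny)=\gamma_n(y)^{-1}\theta(y)$.

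Let $y\mapsto[\mu_y]$ be an equivariant family of projective currents. The function $\beta_\mu(y):=\log(|s(y)^{-1}\mu_y|/|\mu_y|)$ is bounded, and its Birkhoff sums are the values $\log(\langle\gamma_n(y)b,\mu_y\rangle/|\mu_y|)$ of the horofunction of $\mu_y$. Hence the \emph{Lyapunov exponent}
$$\chi_\mu(y):=\lim_{n\to+\infty}\frac1n\log\langle\gamma_n(y)b,\mu_y\rangle$$
exists almost surely, and $\int\chi_\mu\,dm=\int\beta_\mu\,dm$.

The \emph{reversed} cocycle is defined by $\tau^{-1}$ and $y\mapsto s(\tau^{-1}y)^{-1}$. It has the same equivariant families. It replaces $\beta_\mu$ by $-\beta_\mu\circ\tau^{-1}$, so it changes the sign of all exponents.

We will use the following lemma.

\begin{lemma}[Karlsson--Margulis {\cite[Proposition 4.2]{KM99}}]\label{KM}
Assume that $\tau$ is ergodic. Let $a(n,y)$ be integrable functions such that $a(n+k,y)\le a(n,y)+a(k,\tau^ny)$, and assume that $\chi:=\lim\frac1n a(n,y)$ is finite. Then for almost every $y$ and all $\epsilon>0$, there exist $K$ and infinitely many $n$ such that
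$$a(n,y)-a(n-i,\tau^iy)\ge(\chi-\epsilon)i\quad\text{for all } K\le i\le n.$$
\end{lemma}

\subsection{Following a line through a change of basis}

In this section, a \emph{Cayley tree} is the Cayley tree of a free basis of $F_N$. All Cayley trees have the same vertex set $F_N$. Given a line $\ell$ and a Cayley tree $B$, we denote by $\ell_B$ the set of vertices of the geodesic from $\ell^-$ to $\ell^+$ in $B$, in their natural order. For $p,q\in\ell_B$ and $k\in\mathbb{Z}$, the vertex $p+k$ and the integer $q-p$ are thus well-defined. Given a nondegenerate oriented segment $I=[p,q]$ of $B$, we denote by $\Cyl(I)$ the compact open set of all lines $\ell$ such that $p,q\in\ell_B$ and $p<q$.

\begin{lemma}\label{follow}
Let $B$ and $B'$ be two Cayley trees. There exist integers $C,D\ge 1$ and maps $H_\ell:\ell_B\to\ell_{B'}$, for $\ell\in\partial^2F_N$, with the following properties.
\begin{enumerate}
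\item We have $H_{g\ell}(gp)=gH_\ell(p)$ for all $g\in F_N$. For every vertex $p$, the map $\ell\mapsto H_\ell(p)$ is locally constant on the set of lines through $p$.
\item We have $0\le H_\ell(p+1)-H_\ell(p)\le C$, and $H_\ell$ is unbounded in both directions.
\item Let $\ell,\ell'\in\Cyl([p,q])$. Let $p':=H_\ell(p)+D$ and $q':=H_\ell(q)-D$, computed in $\ell_{B'}$. If $p'<q'$, then $\ell'\in\Cyl([p',q'])$, and $H_{\ell'}(p)\le p'<q'\le H_{\ell'}(q)$ in $\ell'_{B'}$.
\end{enumerate}
The maps and the constants are natural under automorphisms of $F_N$.
\end{lemma}

\begin{proof}
Choose $C$ so that the identity of $F_N$ is $C$-bi-Lipschitz from $B$ to $B'$, and so that every vertex of a geodesic of $B$ is at distance at most $C$ in $B'$ from the geodesic of $B'$ with the same endpoints. This is possible by bounded cancellation \cite{Coo87}, and the endpoints are allowed to be at infinity.

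For $p\in\ell_B$, let $\pr(p)$ be the closest point of $\ell_{B'}$ to $p$ in $B'$. Then $d_{B'}(p,\pr(p))\le C$. If $r\le p$ in $\ell_B$, then $r$ is $C$-close to the ray of $B'$ from $p$ to $\ell^-$, so $\pr(r)\le\pr(p)+C$. We can therefore set
$$H_\ell(p):=\max_{r\le p}\pr(r),$$
and we have $d_{B'}(p,H_\ell(p))\le 2C$. The second assertion follows, since $\pr$ is $C$-Lipschitz. The maximum is achieved at a vertex $r$ with $d_{B'}(r,p)\le 3C$, and $\ell_B$ and $\ell_{B'}$ depend continuously on $\ell$. This gives the first assertion.

Let $D:=4C$. In the situation of the third assertion, the vertices $H_{\ell'}(p)$ and $H_{\ell'}(q)$ are $D$-close to $H_\ell(p)$ and $H_\ell(q)$, respectively. Their projections to $\ell_{B'}$ are thus at most $p'$ and at least $q'$, respectively. As $B'$ is a tree and $p'<q'$, the segment from $H_{\ell'}(p)$ to $H_{\ell'}(q)$ runs through $p'$ and then through $q'$. This segment is contained in $\ell'$, and it is positively oriented because $H_{\ell'}$ is nondecreasing.
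\end{proof}

\begin{lemma}\label{transport}
Let $B$ and $B'$ be two Cayley trees, and let $H_\ell:\ell_B\to\ell_{B'}$ be an $F_N$-equivariant Borel family of nondecreasing maps that are unbounded in both directions. Let $\eta$ be a current.
\begin{enumerate}
\item If $H_\ell(p+1)-H_\ell(p)\le A$ for all $\ell\in\Supp(\eta)$ and all $p\in\ell_B$, then $\langle B',\eta\rangle\le A\langle B,\eta\rangle$.
\item Let $I=[p,q]$ be a segment of length $k\ge 1$ in $B$. If $H_\ell(q)-H_\ell(p)\ge E$ for all $\ell\in\Cyl(I)$, then $2k\langle B',\eta\rangle\ge E\,\eta(\Cyl(I))$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $u:\partial^2F_N\times F_N\times F_N\to\mathbb{R}_+$ is Borel and invariant under the diagonal action, then the invariance of $\eta$ gives
\begin{equation}\label{eq-transport}
\int\sum_{r'\in F_N}u(\ell,e,r')\,d\eta(\ell)=\int\sum_{r\in F_N}u(\ell,r,e)\,d\eta(\ell).
\end{equation}
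Notice that for every $r'\in\ell_{B'}$, there is exactly one $r\in\ell_B$ such that $H_\ell(r)\le r'<H_\ell(r+1)$.

For the first assertion, let $u(\ell,r,r')$ be the indicator function of this relation. By \eqref{eq-length}, the left-hand side of \eqref{eq-transport} is at most $2A\langle B,\eta\rangle$, and the right-hand side is $2\langle B',\eta\rangle$.

For the second assertion, we may assume that $p=e$. Let $u(\ell,r,r')$ be the indicator function of the conditions $\ell\in\Cyl(rI)$, $r'\in\ell_{B'}$ and $H_\ell(r)\le r'<H_\ell(r+k)$. The left-hand side of \eqref{eq-transport} is at least $E\,\eta(\Cyl(I))$. For given $\ell$ and $r'$, at most $k$ vertices $r$ satisfy these conditions, so the right-hand side is at most $2k\langle B',\eta\rangle$.
\end{proof}

\subsection{The support determines the Lyapunov exponent}

\begin{proof}[Proof of Theorem \ref{intro-support}]
By ergodic decomposition, we may assume that $\tau$ is ergodic, so that $\chi_\mu$ and $\chi_\nu$ are constants. Suppose that they are different. After reversing the cocycle and exchanging $\mu$ and $\nu$ if necessary, we have
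\begin{equation}\label{eq-assumption}
\chi_\mu>0\quad\text{and}\quad\chi_\mu>\chi_\nu.
\end{equation}
Let $\Lambda_y$ be the common support of $\mu_y$ and $\nu_y$.

\medskip
\noindent\emph{Step 1: the expansion rate of the lamination.}
We lift each of the finitely many values of $s$ to $\Aut$, and denote by $\widehat\gamma_n(y)$ the resulting lift of the cocycle. Let $B_n=B_n(y)$ be the Cayley tree of the basis $\widehat\gamma_n(y)(X)$, which represents $\gamma_n(y)b$. Up to automorphisms, there are only finitely many pairs $(B_n,B_{n+1})$. So Lemma \ref{follow} applies to all of them with the same constants $C$ and $D$ (one may always increase $C$ in its proof). For $i\le n$, let $H^{i,n}_\ell:\ell_{B_i}\to\ell_{B_n}$ be the composition of the corresponding maps, and let
$$A_y(i,n):=\max\left\{H^{i,n}_\ell(p+1)-H^{i,n}_\ell(p):\ell\in\Lambda_y,\ p\in\ell_{B_i}\right\}.$$
We have $1\le A_y(i,n)\le C^{n-i}$. The increments of $H^{i,n}_\ell$ are locally constant in $\ell$, so the condition $A_y(i,n)\ge k$ says that $\nu_y$ charges a certain open set. Hence $A_y(i,n)$ is measurable in $y$. By monotonicity, we have $A_y(0,n)\le A_y(0,i)A_y(i,n)$. By naturality and equivariance, we have $A_y(i,n)=A_{\tau^iy}(0,n-i)$. Kingman's theorem shows that $\frac1n\log A_y(0,n)$ converges almost surely to a constant $\chi$.

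The first assertion of Lemma \ref{transport} gives $\langle B_n,\mu_y\rangle\le A_y(0,n)|\mu_y|$. Therefore $\chi\ge\chi_\mu>0$. We will prove that $\chi_\nu\ge\chi$, which contradicts \eqref{eq-assumption}.

We fix a typical $y$, and drop it from the notation. By Lemma \ref{KM}, there exist $K$ and an infinite set $\mathcal{N}$ of integers such that
\begin{equation}\label{eq-good}
A(i,n)\le e^{-\chi i/2}A(0,n)\quad\text{for all } n\in\mathcal{N}\text{ and all } K\le i\le n.
\end{equation}
We fix $j\ge K$ such that $D\sum_{i>j}e^{-\chi i/2}\le\frac14$.

\medskip
\noindent\emph{Step 2: a segment that is expanded in every line containing it.}
Let $n\in\mathcal{N}$, with $n>j$. Choose $\ell\in\Lambda$ and $p\in\ell_{B_0}$ that achieve the maximum in the definition of $A(0,n)$. Let $p_j:=H^{0,j}_\ell(p)$ and $q_j:=H^{0,j}_\ell(p+1)$. Then
$$H^{j,n}_\ell(q_j)-H^{j,n}_\ell(p_j)=A(0,n),$$
and $I_n:=[p_j,q_j]$ is a nondegenerate segment of $B_j$ of length at most $C^j$. We claim that
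\begin{equation}\label{eq-robust}
H^{j,n}_{\ell'}(q_j)-H^{j,n}_{\ell'}(p_j)\ge\tfrac12A(0,n)\quad\text{for all }\ell'\in\Cyl(I_n).
\end{equation}

For $j\le i<n$, we define inductively vertices of $\ell_{B_{i+1}}$ by
$$p_{i+1}:=H^{i,i+1}_\ell(p_i)+D\quad\text{and}\quad q_{i+1}:=H^{i,i+1}_\ell(q_i)-D.$$
By definition of $A(i+1,n)$, we have
$$0\le H^{i+1,n}_\ell(p_{i+1})-H^{i,n}_\ell(p_i)\le DA(i+1,n)$$
and
$$0\le H^{i,n}_\ell(q_i)-H^{i+1,n}_\ell(q_{i+1})\le DA(i+1,n).$$
Summing over $i$ and using \eqref{eq-good}, we get
$$q_n-p_n\ge A(0,n)-2D\sum_{i=j+1}^nA(i,n)\ge\tfrac12A(0,n).$$
In addition, for all $i\in\{j,\dots,n\}$, we have $H^{i,n}_\ell(p_i)\le p_n<q_n\le H^{i,n}_\ell(q_i)$. So $p_i<q_i$ by monotonicity.

Let $\ell'\in\Cyl(I_n)$. We can now apply Lemma \ref{follow}(3) at each step. Together with the monotonicity of the maps $H^{i,i+1}_{\ell'}$, it shows by induction on $i$ that $\ell'\in\Cyl([p_i,q_i])$, and that
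$$H^{j,i}_{\ell'}(p_j)\le p_i<q_i\le H^{j,i}_{\ell'}(q_j)\quad\text{in }\ell'_{B_i}.$$
The case $i=n$ proves \eqref{eq-robust}.

\medskip
\noindent\emph{Step 3: conclusion.}
There are only finitely many $F_N$-orbits of segments of length at most $C^j$ in $B_j$. The open set $\Cyl(I_n)$ meets $\Lambda=\Supp(\nu)$. Hence there is $c>0$, independent of $n$, such that $\nu(\Cyl(I_n))\ge c$. By \eqref{eq-robust} and the second assertion of Lemma \ref{transport}, we obtain
$$\langle B_n,\nu\rangle\ge\frac{c}{4C^j}\,A(0,n)$$
for all $n\in\mathcal{N}$ with $n>j$. As $\mathcal{N}$ is infinite, this implies that $\chi_\nu\ge\chi$.
\end{proof}

\begin{cor}\label{same-exponent}
Let $\mu$ and $\nu$ be two equivariant families of arational currents such that $\xi(\mu_y)=\xi(\nu_y)$ almost surely. Then $\chi_\mu=\chi_\nu$ almost surely.
\end{cor}

\begin{proof}
By Lemma \ref{nonatomic}, the non-atomic parts $[\mu_y^0]$ and $[\nu_y^0]$ form equivariant families with the same support. So $\chi_{\mu^0}=\chi_{\nu^0}$ by Theorem \ref{intro-support}. The function $u(y):=\log(|\mu^0_y|/|\mu_y|)$ is measurable and finite, and
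$$\log\langle\gamma_n(y)b,\mu_y^0\rangle-\log\langle\gamma_n(y)b,\mu_y\rangle=u(\tau^ny).$$
By Poincar\'e recurrence, the right-hand side is almost surely bounded along a subsequence. Hence $\chi_{\mu^0}=\chi_\mu$, and likewise $\chi_{\nu^0}=\chi_\nu$.
\end{proof}

\section{Convex cocompact subgroups of $\Out$}\label{sec-cc}

\subsection{Invariant measures on bundles of horofunctions}

Let $\Gamma\subseteq\Out$ be a torsion-free subgroup with a finite symmetric generating set $S$. Let $\sigma$ be the shift on $S^{\mathbb{Z}}$. We consider the compact metrizable space
$$Z:=S^{\mathbb{Z}}\times\mathbb{P}M_N\times\mathbb{P}M_N$$
and its homeomorphism
$$\tau(\omega,[\mu],[\nu]):=(\sigma\omega,\omega_1^{-1}[\mu],\omega_1^{-1}[\nu]).$$
Every $\tau$-invariant probability measure $m$ on $Z$ defines a cocycle $\gamma_n=\omega_1\cdots\omega_n$, for which the coordinates $[\mu]$ and $[\nu]$ are equivariant families. We say that $m$ is \emph{geodesic} if almost surely, the word $\omega_1\cdots\omega_n$ is geodesic in $(\Gamma,S)$ for all $n\ge 1$.

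\begin{prop}\label{arational}
Assume that $\Gamma$ is purely fully irreducible, and let $m$ be a geodesic invariant probability measure on $Z$. Then $[\mu]$ and $[\nu]$ are $m$-almost surely arational.
\end{prop}

\begin{proof}
We will use twice the following observation, for $(Z,m)$ and for an extension of it. Let $\theta$ be an equivariant measurable map from an invariant set of positive measure to a countable $\Gamma$-set. Then some value of $\theta$ has a nontrivial stabilizer in $\Gamma$. Indeed, some fiber $\theta^{-1}(x)$ has positive measure. By Poincar\'e recurrence, a typical point of this fiber returns to it at some time $n\ge 1$. Then $\gamma_n^{-1}x=x$, and $\gamma_n\neq 1$ because $m$ is geodesic.

We first show that $\mu$ is almost surely dual to some tree. If $\mu$ is dual to no tree, then by compactness there is $c>0$ such that $\langle T,\mu\rangle\ge c||T||$ for all $T\in\overline{cv_N}$. The function $\Phi\mapsto\langle\Phi b,\mu\rangle$ is then proper on $\Gamma$, so it achieves its minimum on a nonempty finite set $\theta([\mu])\subseteq\Gamma$. The map $\theta$ is Borel, and equivariant for the action of $\Gamma$ by left multiplication. As $\Gamma$ is torsion-free, nonempty finite subsets have trivial stabilizers. By the above observation, the open invariant set on which $\mu$ has no dual tree has measure zero.

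Consider now the compact space
$$Z':=\{(\omega,[\mu],[\nu],[T])\in Z\times\overline{CV_N}:\langle T,\mu\rangle=0\},$$
and extend $\tau$ to $Z'$ by sending $[T]$ to $\omega_1^{-1}[T]$. The image of $Z'$ in $Z$ is closed and has full measure, so $m$ lifts to a probability measure on $Z'$. A limit point of the Ces\`aro averages of this lift is an invariant measure $m'$ on $Z'$ that still projects to $m$.

No tree that appears in $Z'$ belongs to $CV_N$. Assume that $T$ is non-arational with positive $m'$-probability. We apply the observation to the map given by Theorem \ref{reducing}. We get a nontrivial element of $\Gamma$ that preserves a nonempty finite set of vertices of $FF_N$. This element has infinite order and is not fully irreducible, a contradiction. So $T$ is $m'$-almost surely arational, and therefore $[\mu]$ is $m$-almost surely arational. The same argument applies to $[\nu]$.
\end{proof}

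\subsection{Proof of Theorem \ref{intro-main}}

Assume first that $\Gamma$ is convex cocompact. Its orbit maps to $CV_N$ are Lipschitz and $\pi$ is coarsely Lipschitz, so these orbit maps are quasi-isometric embeddings. An element of infinite order has unbounded orbits in $FF_N$, so it is fully irreducible.

We now prove the converse. Both assertions are unaffected by passing to a finite index subgroup, so we may assume that $\Gamma$ is torsion-free. We fix a finite symmetric generating set $S$, with word length $|\cdot|_S$. By assumption, there is $K>0$ such that for all $\Phi\in\Gamma$, we have
\begin{equation}\label{eq-qi}
\dsym(b,\Phi b)\ge\frac1K|\Phi|_S-K.
\end{equation}
Suppose that $\Gamma$ is not convex cocompact. Then there exist $\Phi_n\in\Gamma$ whose lengths $L_n:=|\Phi_n|_S$ tend to $+\infty$, and such that $d_{FF}(\ast,\Phi_n\ast)=o(L_n)$.

\medskip
\noindent\emph{Step 1: an invariant measure with two different exponents.}
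By Theorem \ref{White}, there are primitive elements $g_n$ and $h_n$, with $||g_n||_b\le 2$ and $||h_n||_{\Phi_nb}\le 2$, such that
$$\log\frac{||g_n||_{\Phi_nb}}{||g_n||_b}=d(b,\Phi_nb)\quad\text{and}\quad\log\frac{||h_n||_b}{||h_n||_{\Phi_nb}}=d(\Phi_nb,b).$$
The vertices $\langle g_n\rangle$ and $\langle h_n\rangle$ are at bounded distance from $\ast$ and $\Phi_n\ast$, respectively. Hence
\begin{equation}\label{eq-slow}
d_{FF}(\langle g_n\rangle,\langle h_n\rangle)=o(L_n).
\end{equation}

Choose $\omega^n\in S^{\mathbb{Z}}$ such that $\omega^n_1\cdots\omega^n_{L_n}$ is a geodesic word that represents $\Phi_n$. Let $z_n:=(\omega^n,[\eta_{g_n}],[\eta_{h_n}])$, and let
$$m_n:=\frac1{L_n}\sum_{j=0}^{L_n-1}\delta_{\tau^jz_n}.$$
After passing to a subsequence, the measures $m_n$ converge weakly to an invariant probability measure $m$ on $Z$. For each $k$, the set on which $\omega_1\cdots\omega_k$ is geodesic is closed, and its $m_n$-measure is at least $1-k/L_n$. So $m$ is geodesic.

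The functions $\beta_\mu$ and $\beta_\nu$ of Section \ref{sec-cocycles} are continuous on $Z$. Their sums along the orbit of $z_n$ telescope, and we get
$$L_n\int(\beta_\mu-\beta_\nu)\,dm_n=\log\frac{||g_n||_{\Phi_nb}}{||g_n||_b}-\log\frac{||h_n||_{\Phi_nb}}{||h_n||_b}=\dsym(b,\Phi_nb).$$
By \eqref{eq-qi}, it follows that
\begin{equation}\label{eq-gap}
\int(\chi_\mu-\chi_\nu)\,dm\ge\frac1K>0.
\end{equation}

\medskip
\noindent\emph{Step 2: the two currents define the same boundary point.}
By Proposition \ref{arational}, the currents $[\mu]$ and $[\nu]$ are $m$-almost surely arational. We claim that $\xi(\mu)=\xi(\nu)$ almost surely. Otherwise, the support of $m$ contains a point $(\omega,[\mu],[\nu])$ where $[\mu]$ and $[\nu]$ are arational and $\xi(\mu)\neq\xi(\nu)$. Let $U$ and $C$ be given by Proposition \ref{count} for this pair. The open set $S^{\mathbb{Z}}\times U$ has positive $m$-measure, so
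$$\liminf_{n\to+\infty}m_n(S^{\mathbb{Z}}\times U)>0.$$
On the other hand, we have $\tau^jz_n\in S^{\mathbb{Z}}\times U$ exactly when the prefix $\Phi=\omega_1^n\cdots\omega_j^n$ satisfies $(\Phi^{-1}[\eta_{g_n}],\Phi^{-1}[\eta_{h_n}])\in U$. The prefixes of a geodesic word represent pairwise distinct elements. So Proposition \ref{count} and \eqref{eq-slow} give
$$m_n(S^{\mathbb{Z}}\times U)\le\frac{C\big(d_{FF}(\langle g_n\rangle,\langle h_n\rangle)+1\big)}{L_n}\longrightarrow 0.$$
This contradiction proves the claim.

\medskip
Corollary \ref{same-exponent} now shows that $\chi_\mu=\chi_\nu$ almost surely, which contradicts \eqref{eq-gap}. Hence $\Gamma$ is convex cocompact.\qed

\subsection{Hyperbolic extensions of free groups}

We will apply Theorem \ref{intro-main} through the following consequence of flaring, compare \cite{DT17}. We include the short argument.

\begin{lemma}\label{flaring}
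If $E_\Gamma$ is hyperbolic, then $\Gamma$ is finitely generated, and its orbit maps to $CV_N$ are quasi-isometric embeddings.
\end{lemma}

\begin{proof}
The group $\Gamma$ is a quotient of $E_\Gamma$, so it has a finite symmetric generating set $S$. We lift the elements of $S$ to $\Aut$. Given a geodesic word in $S$, we denote by $\gamma_i\in\Gamma$ its prefixes, and by $\widehat\gamma_i\in E_\Gamma$ their lifts letter by letter. Let $|\cdot|_X$ be the word length on $F_N$.

Hyperbolic extensions satisfy the flaring condition (Mj--Sardar \cite[Proposition 5.8]{MS12}). Applied to the paths $(\widehat\gamma_i)$ and $(g\widehat\gamma_i)$, it gives constants $\lambda>1$, $k\ge 1$ and $M$, independent of the geodesic word and of $g\in F_N$, such that
$$\lambda|\widehat\gamma_i^{-1}(g)|_X\le\max\left\{|\widehat\gamma_{i-k}^{-1}(g)|_X,|\widehat\gamma_{i+k}^{-1}(g)|_X\right\}$$
whenever these prefixes are defined and $|\widehat\gamma_i^{-1}(g)|_X\ge M$. We apply this to $g^r$, divide by $r$, and let $r$ go to $+\infty$. For every $g\neq e$, the numbers $u_i:=||g||_{\gamma_{ik}b}$ thus satisfy $\lambda u_i\le\max\{u_{i-1},u_{i+1}\}$.

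Take $g\in X$, so that $u_0=1\le u_1$. If $u_{i-1}\le u_i$, then $u_{i+1}\ge\lambda u_i$. By induction, we get $u_i\ge\lambda^{i-1}$. Hence $d(b,\gamma_{ik}b)\ge(i-1)\log\lambda$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{intro-extension}]
If $\Gamma$ is convex cocompact and purely atoroidal, then $E_\Gamma$ is hyperbolic by \cite[Theorem 1.1]{DT18}, and $\Gamma$ is purely fully irreducible by Theorem \ref{intro-main}.

Conversely, assume that $\Gamma$ is purely fully irreducible and that $E_\Gamma$ is hyperbolic. Lemma \ref{flaring} and Theorem \ref{intro-main} show that $\Gamma$ is convex cocompact. If an element of infinite order in $\Gamma$ fixed the conjugacy class of some $g\neq e$, then one of its lifts would commute with $g$ in $E_\Gamma$. This would give a subgroup of $E_\Gamma$ isomorphic to $\mathbb{Z}^2$. So $\Gamma$ is purely atoroidal.
\end{proof}

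\subsection{Stretch factors}

The \emph{stretch factor} $\lambda(\Phi)$ of $\Phi\in\Out$ is defined by
$$\log\lambda(\Phi):=\lim_{n\to+\infty}\frac1nd(b,\Phi^{-n}b).$$
By Theorem \ref{White}, it is the largest exponential growth rate of a conjugacy class under iteration of $\Phi$. Given a group $\Gamma$ with a word metric, we denote by $l_\Gamma(\Phi)$ the smallest length of a conjugate of $\Phi$ in $\Gamma$. The following corollary is in the spirit of Kassel and Potrie's characterization of Anosov representations by eigenvalue gaps \cite{KP22}.

\begin{cor}\label{stretch}
Let $\Gamma\subseteq\Out$ be a Gromov hyperbolic subgroup. Then $\Gamma$ is convex cocompact if and only if it is purely fully irreducible and there exist $c,c'>0$ such that $\log\lambda(\Phi)\ge c\,l_\Gamma(\Phi)-c'$ for all $\Phi\in\Gamma$.
\end{cor}

\begin{proof}
Assume that $\Gamma$ is convex cocompact. As $\pi$ is coarsely Lipschitz for $d$, the number $\log\lambda(\Phi)$ is bounded below by a fixed positive multiple of the stable word length of $\Phi$ in $\Gamma$. In a hyperbolic group, this stable length differs from $l_\Gamma(\Phi)$ by a bounded amount. This gives the inequality.

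Conversely, Delzant, Guichard, Labourie and Mozes proved in \cite{DGLM11} that a hyperbolic group $\Gamma$ contains a finite set $P$ such that $|\Phi|_S\le A\max_{\Psi\in P}l_\Gamma(\Psi\Phi)+A$ for some constant $A$ and all $\Phi\in\Gamma$. We also have
$$\log\lambda(\Psi\Phi)\le\dsym(b,\Psi\Phi b)\le\dsym(b,\Psi b)+\dsym(b,\Phi b).$$
So the inequality on stretch factors implies \eqref{eq-qi}, and Theorem \ref{intro-main} applies.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BBKL20} M. Bestvina, K. Bromberg, A. E. Kent and C. J. Leininger, \emph{Undistorted purely pseudo-Anosov groups}, J. Reine Angew. Math. \textbf{760} (2020).

\bibitem{BF14} M. Bestvina and M. Feighn, \emph{Hyperbolicity of the complex of free factors}, Adv. Math. \textbf{256} (2014).

\bibitem{BFH97} M. Bestvina, M. Feighn and M. Handel, \emph{Laminations, trees, and irreducible automorphisms of free groups}, Geom. Funct. Anal. \textbf{7} (1997).

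\bibitem{BR15} M. Bestvina and P. Reynolds, \emph{The boundary of the complex of free factors}, Duke Math. J. \textbf{164} (2015).

\bibitem{Bri00} P. Brinkmann, \emph{Hyperbolic automorphisms of free groups}, Geom. Funct. Anal. \textbf{10} (2000).

\bibitem{Coo87} D. Cooper, \emph{Automorphisms of free groups have finitely generated fixed point sets}, J. Algebra \textbf{111} (1987).

\bibitem{CHR15} T. Coulbois, A. Hilion and P. Reynolds, \emph{Indecomposable $F_N$-trees and minimal laminations}, Groups Geom. Dyn. \textbf{9} (2015).

\bibitem{CM87} M. Culler and J. W. Morgan, \emph{Group actions on $\mathbb{R}$-trees}, Proc. London Math. Soc. \textbf{55} (1987).

\bibitem{CV86} M. Culler and K. Vogtmann, \emph{Moduli of graphs and automorphisms of free groups}, Invent. Math. \textbf{84} (1986).

\bibitem{DGLM11} T. Delzant, O. Guichard, F. Labourie and S. Mozes, \emph{Displacing representations and orbit maps}, in Geometry, rigidity, and group actions, Univ. Chicago Press, 2011.

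\bibitem{DT17} S. Dowdall and S. J. Taylor, \emph{The co-surface graph and the geometry of hyperbolic free group extensions}, J. Topol. \textbf{10} (2017).

\bibitem{DT18} S. Dowdall and S. J. Taylor, \emph{Hyperbolic extensions of free groups}, Geom. Topol. \textbf{22} (2018).

\bibitem{DT19} S. Dowdall and S. J. Taylor, \emph{Contracting orbits in Outer space}, Math. Z. \textbf{293} (2019).

\bibitem{FM02} B. Farb and L. Mosher, \emph{Convex cocompact subgroups of mapping class groups}, Geom. Topol. \textbf{6} (2002).

\bibitem{FM11} S. Francaviglia and A. Martino, \emph{Metric properties of outer space}, Publ. Mat. \textbf{55} (2011).

\bibitem{Ham05} U. Hamenst\"adt, \emph{Word hyperbolic extensions of surface groups}, arXiv:math/0505244.

\bibitem{Ham12} U. Hamenst\"adt, \emph{The boundary of the free splitting graph and the free factor graph}, arXiv:1211.1630.

\bibitem{HH18} U. Hamenst\"adt and S. Hensel, \emph{Stability in Outer space}, Groups Geom. Dyn. \textbf{12} (2018).

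\bibitem{Hor16} C. Horbez, \emph{The horoboundary of outer space, and growth under random automorphisms}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{49} (2016).

\bibitem{Hor16b} C. Horbez, \emph{A short proof of Handel and Mosher's alternative for subgroups of $\mathrm{Out}(F_N)$}, Groups Geom. Dyn. \textbf{10} (2016).

\bibitem{KL09} I. Kapovich and M. Lustig, \emph{Geometric intersection number and analogues of the curve complex for free groups}, Geom. Topol. \textbf{13} (2009).

\bibitem{KL10} I. Kapovich and M. Lustig, \emph{Intersection form, laminations and currents on free groups}, Geom. Funct. Anal. \textbf{19} (2010).

\bibitem{KL06} A. Karlsson and F. Ledrappier, \emph{On laws of large numbers for random walks}, Ann. Probab. \textbf{34} (2006).

\bibitem{KM99} A. Karlsson and G. A. Margulis, \emph{A multiplicative ergodic theorem and nonpositively curved spaces}, Comm. Math. Phys. \textbf{208} (1999).

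\bibitem{KP22} F. Kassel and R. Potrie, \emph{Eigenvalue gaps for hyperbolic groups and semigroups}, J. Mod. Dyn. \textbf{18} (2022).

\bibitem{KL08} A. E. Kent and C. J. Leininger, \emph{Shadows of mapping class groups: capturing convex cocompactness}, Geom. Funct. Anal. \textbf{18} (2008).

\bibitem{MS12} M. Mj and P. Sardar, \emph{A combination theorem for metric bundles}, Geom. Funct. Anal. \textbf{22} (2012).

\bibitem{NPR14} H. Namazi, A. Pettet and P. Reynolds, \emph{Ergodic decompositions for folding and unfolding paths in Outer space}, arXiv:1410.8870.

\bibitem{Rey12} P. Reynolds, \emph{Reducing systems for very small trees}, arXiv:1211.3378.

\end{thebibliography}

\end{document}
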